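# Orbit closures for representation-finite algebras are normal and Cohen–Macaulay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a representation-finite algebra over an algebraically closed field of any characteristic. We prove that every orbit closure in every module variety of $A$ is normal and Cohen–Macaulay and has a rational resolution. This settles the open case of Dynkin quivers of types $E_6$, $E_7$, $E_8$, and it contains the Kraft–Procesi–Donkin theorem on conjugacy classes of matrices. We also find generators for the prime ideals of these orbit closures. For all Dynkin quivers they are the minors given by rank conditions. The proofs use no classification and apply to a larger class of modules over arbitrary algebras.

## 1. Introduction

For which linear group actions are all orbit closures normal? The model result is that of Kraft–Procesi [KP] and Donkin [D1]: closures of conjugacy classes of matrices are normal. For the maximal torus of a simple group acting in a simple module, the question was answered by Kuyumzhiyan [K1, K2] and Bogdanov–Kuyumzhiyan [BK]. We study it for base change acting on representations of quivers and algebras. This setting includes both matrix conjugation and the torus action on the root spaces of $\mathfrak{sl}_n$.

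Let $k$ be an algebraically closed field and $A$ a finitely generated associative $k$-algebra. Modules are finite-dimensional left modules. The group $GL_d$ acts on the affine scheme $\operatorname{rep}_A(d)$ of $A$-module structures on $k^d$. A module $M$ of dimension $d$ determines an orbit $O_M$. We give its closure $\overline O_M$ the reduced structure.

### Previous results

The singularities of $\overline O_M$ are surveyed in [Z4]. The best results known to me are the following.

* For Dynkin quivers of types $A$ and $D$, orbit closures are normal and Cohen–Macaulay, with rational singularities in characteristic zero. This is due to Abeasis–Del Fra–Kraft [ADK], Lakshmibai–Magyar [LM] and Bobiński–Zwara [BZ1, BZ2].
* In type $E$, all three properties have been open; see the introductions of [LW] and [KLR]. They were known in characteristic zero for hypersurfaces [L] and, more generally, for "1-step" orbits [S, LW]. Zwara proved regularity in codimension two [Z3].
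* For general representation-finite algebras, Zwara constructed resolutions and proved that orbit closures are unibranch [Z1]. Other descriptions of resolutions are given in [CS, PS].
* For Dynkin quivers, rank conditions define orbit closures set-theoretically [B3]. They were known to generate the prime ideal in type $A$ [LM, RZ].
* In characteristic zero, every connected non-Dynkin quiver without oriented cycles has an orbit closure that is neither unibranch nor Cohen–Macaulay [Z2, C].

### New results

Let $\operatorname{cogen}M$ be the category of modules that embed in some $M^n$. Following [PS], call $M$ *cogen-finite* if this category has finitely many indecomposables up to isomorphism. Define *gen-finite* in the same way, using quotients of the $M^n$. Over a representation-finite algebra every module has both properties.

**Theorem A.** *Let $M$ be cogen-finite or gen-finite. Then $\overline O_M$ is normal and Cohen–Macaulay. There is a projective birational morphism $\pi:Z^\circ\to\overline O_M$, with $Z^\circ$ smooth, such that*
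$$\pi_*\mathcal O_{Z^\circ}=\mathcal O_{\overline O_M},\qquad R^i\pi_*\mathcal O_{Z^\circ}=R^i\pi_*\omega_{Z^\circ}=0\quad(i>0).$$
*In characteristic zero, $\overline O_M$ therefore has rational singularities.*

To describe the equations, put $R=k[\operatorname{rep}_A(d)]$ and let $\mathbf N=R^d$ be the universal module. Write $[X,N]=\dim\operatorname{Hom}_A(X,N)$. For an $A$-module $X$, set
$$L_X=\operatorname{Hom}_R(\mathbf N,R)\otimes_AX .$$
The fibre of $L_X$ at a point $N$ is dual to $\operatorname{Hom}_A(X,N)$. A presentation of $X$ gives a presentation matrix for $L_X$. The minors of this matrix that express $[X,N]\ge[X,M]$ generate the Fitting ideal $\operatorname{Fitt}_{[X,M]-1}(L_X)$. We call them the *rank conditions* for $X$.

For a nilpotent $\nu\in\operatorname{End}_A(X)$, let $L_{X,\nu}$ be the $R[t]$-module $L_X$ with $t$ acting as $1\otimes\nu$.

**Theorem B.** *Let $M$ be cogen-finite. The prime ideal of $\overline O_M$ in $R$ is generated by the coefficients of $t^j$, $j<[X,M]$, in the elements of $\operatorname{Fitt}_0(L_{X,\nu})\subset R[t]$. Here $X$ runs through the indecomposables of $\operatorname{cogen}M$, and $\nu$ through the nilpotent endomorphisms of $X$.*

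The ideal $\operatorname{Fitt}_0(L_{X,0})$ is generated by the $t^j\operatorname{Fitt}_j(L_X)$, so $\nu=0$ gives exactly the rank conditions for $X$. Nonzero $\nu$ are needed in general. For example, they supply the trace of a square-zero matrix.

**Corollary C.** *For a Dynkin quiver of any type and orientation, every orbit closure in every representation space satisfies the conclusions of Theorem A, and its prime ideal is generated by rank conditions. In characteristic zero, a connected quiver without oriented cycles has all orbit closures normal if and only if it is Dynkin.*

**Corollary D.** *The conclusions of Theorem A hold for:*

1. *preprojective representations and preinjective representations of any quiver without oriented cycles;*
2. *representations of an acyclic extended Dynkin quiver that have no nonzero preinjective summand, or no nonzero preprojective summand.*

The restriction in (2) cannot be dropped. The non-normal example in [Z2] is the direct sum of a projective and an injective representation of the Kronecker quiver.

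### The method

We use a form of Zwara's resolution [Z1], realized inside a Quot scheme over an Auslander-type algebra. This Quot scheme is the stable part of a space of quiver representations with relations, modulo base change. Kraft and Procesi worked with a similar space and proved that it is a normal complete intersection. We need no such property outside the stable locus.

Instead we show that cohomology classes on the stable locus extend to classes of the Koszul complex of the relations on the whole space. The extension is built by pull–push along correspondences that modify a representation at one vertex. A fixed finite sequence of modifications makes every representation stable.

The use of a trace map to split cohomology is in the spirit of Kovács [Ko]. The resulting comparison resembles Teleman's quantization theorem [T]. For acyclic quivers it is close to Craw's vanishing theorem on towers of Grassmannians [Cr].

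## 2. Results quoted from invariant theory

Fix a finite quiver and a dimension vector $v$. Let $\operatorname{Rep}(v)$ be the representation space and $GL(v)=\prod_x GL_{v_x}$. A *cycle element at $x$* is a $k$-linear combination $w$ of closed paths of positive length at $x$. It defines invariants $\sigma_j(w)$ by
$$\det(1+tV(w))=1+\sum_{j\geq 1}\sigma_j(w)(V)\,t^j .$$

**(I1)** The algebra $k[\operatorname{Rep}(v)]$ has a good filtration [D2]. Hence, if $G$ is the product of some of the factors $GL_{v_x}$ and $\chi$ is a character of $G$, then $H^i(G,k[\operatorname{Rep}(v)]\otimes\chi)=0$ for $i>0$ [J, II.4].

**(I2)** (Donkin [D2].) The algebra $k[\operatorname{Rep}(v)]^{GL(v)}$ is generated by the $\sigma_j(w)$ with $w$ a closed path.

**(I3)** (Zubkov [Zu].) For $v\le u$, the restriction map $k[\operatorname{Rep}(u)]^{GL(u)}\to k[\operatorname{Rep}(v)]^{GL(v)}$ is surjective. Its kernel is generated by the $\sigma_j(w)$, where $w$ is a cycle element at a vertex $x$ and $j>v_x$.

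Zubkov presents the invariant ring for each $v$ as the quotient of one free algebra by these relations, which gives the form stated here. We use (I3) only for Theorem B.

## 3. A vanishing theorem for Quot schemes

### 3.1. Setting and statement

Paths are composed from right to left. Let $\Gamma$ be a basic finite-dimensional algebra with radical $J$ and a complete set of primitive orthogonal idempotents $e_1,\dots,e_n$. Assume
$$e_iJe_i\subset\Gamma(e_1+\dots+e_{i-1})\Gamma\qquad(1\le i\le n).\tag{H}$$
In particular $e_1Je_1=0$. Write $S_x$ for the simple module at $x$.

Let $P$ be a $\Gamma$-module and $\Gamma^+$ the one-point extension of $\Gamma$ by $P$. Thus $\Gamma^+$ has a new source vertex $\infty$, and $\operatorname{rad}(\Gamma^+e_\infty)=P$. A $\Gamma^+$-module with $k$ at $\infty$ is a $\Gamma$-module $V$ together with a homomorphism $P\to V$.

Write $\Gamma^+=kQ^+/\mathfrak i^+$ with $\mathfrak i^+$ admissible, and let $\mathfrak j$ be the arrow ideal. Deleting $\infty$ gives a presentation $\Gamma=kQ/\mathfrak i$. Choose a set $\mathcal R\subset\mathfrak i^+$ lifting a basis of $\mathfrak i^+/(\mathfrak j\mathfrak i^++\mathfrak i^+\mathfrak j)$, such that each $\rho\in\mathcal R$ has a single source $s\rho$ and a single target $t\rho$. Let $Q^\sharp$ be obtained from $Q^+$ by adding finitely many arrows from vertices of $Q$ to $\infty$. We add no relations.

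Fix a dimension vector $v$ with $v_\infty=1$, and put $V_x=k^{v_x}$. Define
$$G=\prod_{x\ne\infty}GL(V_x),\qquad \mathbb A=\operatorname{Rep}(Q^\sharp,v),\qquad \mathbb E=\bigoplus_{\rho\in\mathcal R}\operatorname{Hom}(V_{s\rho},V_{t\rho}),$$
and let $\mu:\mathbb A\to\mathbb E$ evaluate the relations. Let $\mathcal X\subset\mu^{-1}(0)$ be the closed subscheme on which all of $\mathfrak i^+$ vanishes.

A representation is *stable* if it is generated by $V_\infty$. Let $\mathbb A^s$ and $\mathcal X^s$ be the open sets of stable points. Then $\mathcal X^s$ is a principal $G$-bundle over a scheme $\widehat Z$. This scheme is a vector bundle over the projective scheme $Z$ of quotients of $P$ with dimension vector $(v_x)_{x\neq\infty}$. The fibre coordinates are the added arrows.

For $x\ne\infty$, put
$$b_x=\sum_{ta=x}v_{sa},\qquad r_x=\sum_{t\rho=x}v_{s\rho},\qquad m_x=b_x-r_x-v_x,$$
where $a$ runs through arrows and $\rho$ through $\mathcal R$. For $c\in\mathbb Z^n$, let $\mathcal L_c=\bigotimes_x(\det V_x)^{c_x}$. We regard this as a line bundle on the quotient stack $[\mathbb A/G]$ and on $\widehat Z$. On $\widehat Z$, the $V_x$ are the tautological quotient bundles.

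Let $\mathfrak r\subset k[\mathbb A]^G$ be the ideal generated by the $\sigma_j(w)$ for cycle elements $w$ in the two-sided ideal $(\mathcal R)\subset kQ^\sharp$.

**Theorem 3.1.** *Assume (H), and assume that $\mathcal X^s$ is nonempty of pure codimension $\dim\mathbb E$ in $\mathbb A$.*

1. *If $c_x\ge-m_x$ for all $x$, then $H^i(\widehat Z,\mathcal L_c)=0$ for $i>0$.*
2. *If all $m_x\ge0$, then $k[\mathbb A]^G\to H^0(\widehat Z,\mathcal O)$ is surjective.*
3. *If all $m_x\ge0$, there is $\varepsilon\in k[\mathbb A]^G$ such that $\varepsilon f\in\mathfrak r$ for every $f$ in the kernel of this map. One can take $\varepsilon$ to be a polynomial with constant term $1$ in the $\sigma_j(w)$, for closed paths $w$ of $Q$.*

### 3.2. The Koszul complex

**Lemma 3.2.** *The subscheme $\mathcal X$ is open and closed in $\mu^{-1}(0)$.*

*Proof.* For all large $l$, we have $\mathfrak j^l\subset\mathfrak i^+\subset(\mathcal R)+\mathfrak j^l$ in $kQ^+$. Let $\mathfrak a_l\subset k[\mu^{-1}(0)]$ be generated by the matrix entries of all paths of length $l$ in $Q^+$. The ideal $\mathfrak a$ of $\mathcal X$ equals $\mathfrak a_l$ for all large $l$. Hence $\mathfrak a=\mathfrak a_{2l}\subset\mathfrak a_l^2=\mathfrak a^2$, so $\mathfrak a$ is generated by an idempotent. ∎

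Write $\mu^{-1}(0)=\mathcal X\sqcup\mathcal X'$ and $\Omega=\mathbb A\setminus\mathcal X'$. Let $K=K(\mu)$ be the Koszul complex, with $\mathcal O\otimes\Lambda^j\mathbb E^*$ in cohomological degree $-j$. For a $G$-stable open set $U\subset\mathbb A$, consider the hypercohomology
$$\mathsf H^i(U,c)=H^i([U/G],K\otimes\mathcal L_c).$$
These groups are $k[\mathbb A]^G$-modules. The map $\mathcal O\to K$ assigns to $f\in k[\mathbb A]^G$ a class $[f]\in\mathsf H^0(U,0)$.

The complex $K$ is exact outside $\mu^{-1}(0)$. Mayer–Vietoris therefore gives
$$\mathsf H^i(U,c)=\mathsf H^i(U\cap\Omega,c)\oplus\mathsf H^i(U\setminus\mathcal X,c).\tag{1}$$
By the codimension hypothesis, $K$ resolves $\mathcal O_{\mathcal X^s}$ on $\mathbb A^s\cap\Omega$. Thus
$$\mathsf H^i(\mathbb A^s\cap\Omega,c)=H^i(\widehat Z,\mathcal L_c).\tag{2}$$

**Lemma 3.3.** *We have $\mathsf H^i(\mathbb A,c)=0$ for all $c$ and all $i>0$. The map $k[\mathbb A]^G\to\mathsf H^0(\mathbb A,0)$ is surjective, and its kernel lies in $\mathfrak r$.*

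*Proof.* In positive characteristic the terms of $K$ need not be $G$-acyclic, so we replace $K$ by a truncated bar complex. Let $S=k[\mathbb E]=\bigoplus_l S^l$, and put
$$C_j=\bigoplus_{\substack{l_1,\dots,l_j\ge1\\ l_1+\dots+l_j\le\dim\mathbb E}}k[\mathbb A]\otimes S^{l_1}\otimes\dots\otimes S^{l_j}.$$
The differential sends $f\otimes s_1\otimes\dots\otimes s_j$ to
$$f\mu^*(s_1)\otimes s_2\otimes\dots\otimes s_j+\sum_{i=1}^{j-1}(-1)^if\otimes s_1\otimes\dots\otimes s_is_{i+1}\otimes\dots\otimes s_j .$$

Antisymmetrization is an equivariant chain map $K\to C$. Filter $C$ by $\sum l_i$ and $K$ by exterior degree. The associated graded map is a quasi-isomorphism, because antisymmetrization identifies $\Lambda^\bullet\mathbb E^*$ with $\operatorname{Tor}^S_\bullet(k,k)$. So $K\to C$ is a quasi-isomorphism of bounded complexes.

Each $C_j$ is a $G$-summand of $k[\mathbb A\times\mathbb E^j]$, which is the coordinate ring of a quiver representation space. By (I1), the complex $(C\otimes\mathcal L_c)^G$ computes $\mathsf H^\bullet(\mathbb A,c)$. It lies in nonpositive cohomological degrees, and $C_0=k[\mathbb A]$. This proves the vanishing and the surjectivity.

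An element of the kernel has the form $F(V,\mu(V))$, where $F\in k[\mathbb A\times\mathbb E]^G$ and $F(V,0)=0$. Apply (I2) to the quiver with one extra arrow for each relation. Invariants of $G$ and of $GL(v)$ agree, since $v_\infty=1$. Thus $F$ lies in the ideal generated by the $\sigma_j$ of closed paths that use an extra arrow. Substituting $\mu$ gives an element of $\mathfrak r$. ∎

### 3.3. Modification at a vertex

Fix $x\ne\infty$ and put $B_x=\bigoplus_{ta=x}V_{sa}$. The arrows ending at $x$ form a map $\beta:B_x\to V_x$. It is surjective at stable points, so $b_x\ge v_x$.

Let $\widetilde{\mathbb A}$ parametrize a point $V\in\mathbb A$, a quotient $g:B_x\twoheadrightarrow V'_x$ of dimension $v_x$, and a map $\varphi:V'_x\to V_x$ such that $\beta=\varphi g$. It is a vector bundle over a Grassmannian. The projection $p:\widetilde{\mathbb A}\to\mathbb A$ is projective and $G$-equivariant. It is an isomorphism over the locus where $\beta$ is surjective, and $\varphi$ is invertible there. Put
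$$\mathcal D=\det V_x\otimes(\det V'_x)^{-1},\qquad\delta=\det\varphi\in H^0(\widetilde{\mathbb A},\mathcal D).$$

**Lemma 3.4.** *The section $\delta^{b_x-v_x}$ induces an equivariant isomorphism $\mathcal O_{\mathbb A}\to Rp_*\mathcal D^{b_x-v_x}$.*

*Proof.* If $b_x=v_x$, then $p$ is an isomorphism. Suppose $b_x>v_x$. On the Grassmannian, $\operatorname{Sym}(V'_x\otimes V_x^*)$ has no higher cohomology, by the Cauchy filtration and Kempf's vanishing theorem. Since $p$ is birational onto a smooth variety, $Rp_*\mathcal O=\mathcal O$.

The canonical bundle of the Grassmannian is $(\det V_x')^{-b_x}\otimes(\det B_x)^{v_x}$. It follows that the relative canonical bundle of $p$ is $\mathcal D^{b_x-v_x}$. By Grothendieck duality, $Rp_*\mathcal D^{b_x-v_x}$ is a line bundle in degree zero. Our map is an isomorphism where $\beta$ is surjective. The complement has codimension $b_x-v_x+1\ge2$, so the map is an isomorphism everywhere. ∎

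A point of $\widetilde{\mathbb A}$ determines a second representation $V'$ of $Q^\sharp$. For $y\ne x$, put $V'_y=V_y$ and $\Phi_y=\mathrm{id}$. Put $\Phi_x=\varphi$. Let $g_a:V_{sa}\to V_x'$ be the components of $g$, and define
$$V'(a)=\begin{cases}g_a\Phi_{sa}&\text{if }ta=x,\\ V(a)\Phi_{sa}&\text{if }ta\ne x.\end{cases}\tag{3}$$
Then $\Phi:V'\to V$ is a morphism of representations. The family $V'$ defines a morphism
$$q:[\widetilde{\mathbb A}/G]\to[\mathbb A/G].$$
Where $\delta\ne0$, the map $\Phi$ gives an isomorphism $q\cong p$.

Let $\widetilde{\mathbb E}=\bigoplus_\rho\operatorname{Hom}(V_{s\rho},V'_{t\rho})$, and define a section $\tilde\mu$ of this bundle as follows. If $t\rho\ne x$, put $\tilde\mu_\rho=V(\rho)$. If $t\rho=x$, write $\rho=\sum_{ta=x}a\rho_a$ and put $\tilde\mu_\rho=\sum_a g_aV(\rho_a)$. In both cases,
$$V(\rho)=\Phi_{t\rho}\,\tilde\mu_\rho,\qquad V'(\rho)=\tilde\mu_\rho\,\Phi_{s\rho}.\tag{4}$$

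Let $\widetilde{\mathcal X}$ be the zero set of $\tilde\mu$. For a point of $\widetilde{\mathcal X}$, we call $V'$ a *modification of $V$ at $x$*. For a $G$-stable open set $U\supset\mathbb A^s$, put
$$U^{(x)}=\mathbb A\setminus p(\widetilde{\mathcal X}\setminus q^{-1}U).$$
This is the set of representations all of whose modifications at $x$ lie in $U$. It is $G$-stable, it is open because $p$ is proper, and it contains $\mathbb A^s$.

**Proposition 3.5.** *If $c_x\ge-m_x$, there is a linear map*
$$\tau_x:\mathsf H^i(U,c)\to\mathsf H^i(U^{(x)},c)$$
*such that $\tau_x(\alpha)$ and $\alpha$ have the same restriction to $\mathbb A^s$. When $c=0$, it satisfies $\tau_x[f]=[f]$ for all $f\in k[\mathbb A]^G$.*

*Proof.* Let $\widetilde K$ be the Koszul complex of $\tilde\mu$. Composition with $\Phi$ on the left and on the right gives bundle maps
$$\theta_p:\widetilde{\mathbb E}\to p^*\mathbb E,\qquad\theta_q:\widetilde{\mathbb E}\to q^*\mathbb E .$$
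By (4), they send $\tilde\mu$ to $p^*\mu$ and $q^*\mu$. So they induce chain maps $\theta_p^*:p^*K\to\widetilde K$ and $\theta_q^*:q^*K\to\widetilde K$.

The bundles $\widetilde{\mathbb E}$ and $p^*\mathbb E$ have the same rank, and $\det\theta_p=\delta^{r_x}$. Dualize $\theta_p^*$, and use the self-duality $K^\vee\cong K\otimes\det\mathbb E[-\dim\mathbb E]$ and its analogue for $\widetilde K$. This gives a chain map
$$\widetilde K\to p^*K\otimes\mathcal D^{r_x}.$$
In degree zero it is multiplication by $\delta^{r_x}$. Where $\delta\ne0$, it equals $\delta^{r_x}(\theta_p^*)^{-1}$.

Tensor this map with $q^*\mathcal L_c=p^*\mathcal L_c\otimes\mathcal D^{-c_x}$. Then multiply by $\delta^{m_x+c_x}$, which is regular by hypothesis. Since $r_x+m_x=b_x-v_x$, we obtain
$$\kappa:\widetilde K\otimes q^*\mathcal L_c\to p^*(K\otimes\mathcal L_c)\otimes\mathcal D^{b_x-v_x}.$$

Let $\alpha\in\mathsf H^i(U,c)$. Restrict $\theta_q^*q^*\alpha$ to $q^{-1}U\cap p^{-1}U^{(x)}$. This open set contains $\widetilde{\mathcal X}\cap p^{-1}U^{(x)}$, and $\widetilde K$ is exact outside $\widetilde{\mathcal X}$. By Mayer–Vietoris, the class extends uniquely to an equivariant class $\tilde\alpha$ on $p^{-1}U^{(x)}$. By Lemma 3.4 and the projection formula, there is a unique class $\tau_x(\alpha)\in\mathsf H^i(U^{(x)},c)$ with
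$$\kappa(\tilde\alpha)=\delta^{b_x-v_x}\,p^*\tau_x(\alpha).$$

Over $\mathbb A^s$, we have
$$\kappa\theta_q^*=\delta^{b_x-v_x}\cdot\big(\delta^{c_x}(\theta_p^*)^{-1}\theta_q^*\big).$$
The map in parentheses is the isomorphism $q^*(K\otimes\mathcal L_c)\cong p^*(K\otimes\mathcal L_c)$ induced by $\Phi$. It takes $q^*\alpha$ to $p^*\alpha$. This proves the assertion about restrictions.

Finally, let $c=0$ and $f\in k[\mathbb A]^G$. The functions $q^*f$ and $p^*f$ agree where $\delta\ne0$, hence everywhere. Since $\kappa\theta_q^*$ is $\delta^{b_x-v_x}$ in degree zero, $\tau_x[f]=[f]$. ∎

### 3.4. Modifications reach the stable locus

Let $\mathfrak m_x=J+\sum_{y\ne x}ke_y$ be the annihilator of $S_x$. Consider the right exact functor $T_x=\mathfrak m_x\otimes_\Gamma-$ on $\Gamma$-modules.

For $V\in\mathbb A$, let $\overline V$ be the quotient of $V$ by the subrepresentation generated by $V_\infty$. It is a representation of $Q$. It vanishes exactly when $V$ is stable, and it is a $\Gamma$-module when $V\in\mathcal X$.

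**Lemma 3.6.** *Suppose $\overline V$ is a $\Gamma$-module and $V'$ is a modification of $V$ at $x$. Then $\overline{V'}$ is a quotient of $T_x\overline V$. In particular, it is a $\Gamma$-module.*

*Proof.* For $y\ne x$ we have $e_y\mathfrak m_x=e_y\Gamma$, so $(T_x\overline V)_y=\overline V_y$. The right module $e_x\mathfrak m_x=e_xJ$ has the presentation
$$\bigoplus_{t\rho=x}e_{s\rho}\Gamma\xrightarrow{(\rho_a)}\bigoplus_{ta=x}e_{sa}\Gamma\to e_xJ\to0,$$
where only arrows and relations starting in $Q$ occur. Indeed, the kernel of the map onto $e_xJ$ is $e_x\mathfrak i/e_x\mathfrak j\mathfrak i$, and the relations generate it by Nakayama's lemma. Hence
$$(T_x\overline V)_x=\operatorname{coker}\Big(\bigoplus_{t\rho=x}\overline V_{s\rho}\to\bigoplus_{ta=x}\overline V_{sa}\Big).\tag{5}$$

Let $W\subset V$ and $W'\subset V'$ be the subrepresentations generated at $\infty$. Then $\Phi(W')=W$. Thus $\overline{V'}_y=\overline V_y$ for $y\ne x$. Also $g_a(W_{sa})=V'(a)(W'_{sa})\subset W'_x$. So $g$ induces a surjection $\bigoplus_{ta=x}\overline V_{sa}\to\overline{V'}_x$. It factors through (5), because $\tilde\mu=0$.

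We have obtained a vertexwise surjective map $T_x\overline V\to\overline{V'}$. Its composite with the map $\overline{V'}\to\overline V$ induced by $\Phi$ is the multiplication map $\operatorname{mult}:T_x\overline V\to\overline V$. An arrow $a$ sends $z\in T_x\overline V$ to $a\otimes\operatorname{mult}(z)$. Comparison with (3) shows that our map commutes with all arrows. ∎

**Lemma 3.7.** *Under (H), there are vertices $x_1,\dots,x_l$ with $T_{x_1}\cdots T_{x_l}=0$.*

*Proof.* We use induction on $n$. For $n=1$, we have $\Gamma=k$ and $T_1=0$.

Put $e=e_1$, so that $e\Gamma e=k$. The algebra $\Gamma/\Gamma e\Gamma$ satisfies (H). For $y\ne1$, we have $\mathfrak m_ye=\Gamma e$, and therefore $\mathfrak m_y\Gamma e\Gamma=\Gamma e\Gamma$. So on modules killed by $e$, the functor $T_y$ agrees with the corresponding functor for $\Gamma/\Gamma e\Gamma$. By induction, some composite $T$ of functors $T_y$ with $y\ne1$ annihilates every module killed by $e$. Moreover $T(\Gamma e)=\Gamma e$.

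For any module $N$, the cokernel of $\Gamma e\otimes_keN\to N$ is killed by $e$. By right exactness, $N'=TN$ is a quotient of a direct sum of copies of $\Gamma e$. Hence $\Gamma e\otimes_keN'\to N'$ is surjective. Its kernel is killed by $e$, since $e\Gamma e=k$. Applying $T$ again gives
$$T^2N\cong\Gamma e\otimes_keN'.$$
Finally, $T_1(\Gamma e)=Je$ is killed by $e$. Therefore $T\,T_1\,T^2=0$. ∎

### 3.5. Proof of Theorem 3.1

Take $x_1,\dots,x_l$ from Lemma 3.7. Put $U_0=\mathbb A^s$ and $U_j=U_{j-1}^{(x_j)}$. Start with $V\in\mathcal X$ and modify successively at $x_l,\dots,x_1$. By Lemma 3.6 and right exactness, the result is stable, whatever choices are made. Thus $\mathcal X\subset U_l$. By (4), points outside $\mu^{-1}(0)$ have no modifications, so they also lie in $U_l$. Hence $\Omega\subset U_l$.

Assume $c_x\ge-m_x$ for all $x$. Composing the maps $\tau_{x_j}$ and restricting to $\Omega$ gives
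$$\tau:\mathsf H^i(\mathbb A^s,c)\to\mathsf H^i(\Omega,c),$$
which commutes with restriction to $\mathbb A^s\cap\Omega$. By (1), every class on $\mathbb A^s\cap\Omega$ extends to $\mathbb A^s$. Using $\tau$, it therefore extends to $\Omega$. By (1) again, it extends to $\mathbb A$. In view of (2), the map
$$\mathsf H^i(\mathbb A,c)\to H^i(\widehat Z,\mathcal L_c)$$
is surjective. Parts 1 and 2 now follow from Lemma 3.3.

For part 3, use Lemma 3.3 to choose $\varepsilon$ whose class is $([1],0)$ in the decomposition (1) for $U=\mathbb A$. The map $\mu$ and the decomposition of its zero scheme do not involve the added arrows. So we can make this choice for $Q^+$ and pull it back. All closed paths of $Q^+$ lie in $Q$, and $\varepsilon(0)=1$ because $0\in\mathcal X$. By (I2), $\varepsilon$ has the stated form.

Suppose $f$ vanishes on $\widehat Z$. By (1) and (2), $[\varepsilon f]=0$ on $\mathbb A^s$. Applying $\tau$ gives $[\varepsilon f]=0$ on $\Omega$. This class also vanishes on $\mathbb A\setminus\mathcal X$, so it vanishes on $\mathbb A$. By Lemma 3.3, $\varepsilon f\in\mathfrak r$. ∎

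## 4. Proof of Theorem A

Transposition identifies $\operatorname{rep}_A(d)$ with $\operatorname{rep}_{A^{\rm op}}(d)$ and exchanges the two hypotheses. So assume that $M\neq 0$ is cogen-finite. Replacing $A$ by $A/\operatorname{ann}M$ changes neither $\overline O_M$ nor $\mathcal C=\operatorname{cogen}M$. We may therefore assume that $A$ is finite-dimensional and belongs to $\mathcal C$.

### 4.1. The Quot scheme

List the indecomposables $X_1,\dots,X_n$ of $\mathcal C$ in order of nondecreasing dimension. Put $\Gamma=\operatorname{End}_A(\bigoplus X_i)^{\rm op}$. We regard $\Gamma$-modules as contravariant $k$-linear functors $F$ on $\mathcal C$, with $F_x=F(X_x)$. The projective modules are the functors $\operatorname{Hom}_A(-,X)$ with $X\in\mathcal C$.

A noninvertible endomorphism of $X_i$ factors through its image. This image lies in $\mathcal C$ and has smaller dimension, so it is a direct sum of modules $X_j$ with $j<i$. Thus (H) holds.

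Let $I=\operatorname{Hom}_k(A,k^d)$, with $(a\gamma)(b)=\gamma(ba)$. Let $I_0\subset I$ be the kernel of evaluation at $1$. Put
$$P=\operatorname{Hom}_A(-,I)|_{\mathcal C}\cong\operatorname{Hom}_k(\operatorname{Hom}_A(A,-),k^d).$$
Since $A\in\mathcal C$, the $\Gamma$-module $P$ is injective. Also $P(A)=I$.

Each $N\in\operatorname{rep}_A(d)$ embeds in $I$ by $z\mapsto(a\mapsto az)$. In particular, $F_0=\operatorname{Hom}_A(-,M)$ is a submodule of $P$. Let $v$ be the dimension vector of $P/F_0$. We use the notation of §3.1 for these data. Thus $Z$ parametrizes the quotients $V=P/F$ of dimension vector $v$.

**Lemma 4.1.** *The number $m_x$ is the multiplicity of $X_x$ as a summand of $M$. The scheme $Z$ is smooth of pure dimension $\dim O_M$, and the codimension hypothesis of Theorem 3.1 holds.*

*Proof.* Let $Y$ be any $A$-module and $F$ a subfunctor of $\operatorname{Hom}_A(-,Y)|_{\mathcal C}$. A surjection $\operatorname{Hom}_A(-,X)\to F$ with $X\in\mathcal C$ comes from a map $f:X\to Y$. Its kernel is $\operatorname{Hom}_A(-,\ker f)$, and $\ker f\in\mathcal C$. Hence $\operatorname{pd}F\le1$.

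This applies to the radicals of the projective $\Gamma$-modules and to all submodules of $P$. So $\Gamma$ and $\Gamma^+$ have global dimension at most two. Let $\chi=\sum_i(-1)^i\dim\operatorname{Ext}^i$ be the Euler form of $\Gamma^+$. It depends only on dimension vectors, and it restricts to the Euler form of $\Gamma$.

The numbers of arrows and of relations from $y$ to $x$ are $\dim\operatorname{Ext}^1(S_y,S_x)$ and $\dim\operatorname{Ext}^2(S_y,S_x)$, respectively (see [B1]). Consequently
$$m_x=-\chi(\Gamma^+e_\infty/F_0,\,S_x)=\chi(F_0,S_x)=\dim S_x(M).$$
This is the stated multiplicity.

The tangent space of $Z$ at $V=P/F$ is $\operatorname{Hom}_\Gamma(F,V)$. We have $\operatorname{Ext}^1(F,P)=0$ and $\operatorname{Ext}^2(F,F)=0$, so $\operatorname{Ext}^1(F,V)=0$. The tangent space therefore has dimension
$$\chi(F,V)=\chi(F_0,P/F_0)=\sum_xm_xv_x=d^2-[M,M]=\dim O_M .$$
On the other hand, Lemma 3.2 and Krull's theorem show that every component of $Z$ has dimension at least
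$$\dim\operatorname{Rep}(Q^+,v)-\dim\mathbb E-\dim G=\sum_xm_xv_x .$$
So equality holds everywhere, and $Z$ is smooth. ∎

### 4.2. Functions

Fix a decomposition $A=\bigoplus_xX_x^{n_x}$, so that $V(A)=\bigoplus_xV_x^{n_x}$. Fix also a basis of $I_0$. Form $Q^\sharp$ by adding $n_x\dim I_0$ arrows from $x$ to $\infty$. Together, these arrows represent a linear map $\psi:V(A)\to I_0$.

Put $\mathbb B=\operatorname{Hom}_k(I,I_0)$. Composing $\psi$ with $I\twoheadrightarrow V(A)$ identifies
$$\widehat Z=\{(F,h)\in Z\times\mathbb B:\ h(F(A))=0\}.$$
The projection $\hat\pi:\widehat Z\to\mathbb B$ is projective. Let $\widehat Y$ be its reduced image.

**Lemma 4.2.** *The variety $Z$ is irreducible, and $R\hat\pi_*\mathcal O_{\widehat Z}=\mathcal O_{\widehat Y}$.*

*Proof.* All $m_x$ are nonnegative. By Theorem 3.1 and (I2), $\mathcal O_{\widehat Z}$ has no higher cohomology, and its global sections are generated by the $\sigma_j(w)$ for closed paths $w$.

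If $w$ avoids $\infty$, it acts nilpotently. Then $\sigma_j(w)=0$ on the reduced scheme $\widehat Z$.

Otherwise we may rotate $w$ so that it starts at $\infty$, which does not change $\sigma_j(w)$. Since $v_\infty=1$, it suffices to consider the scalar given by a path from $\infty$ to some $x$ in $Q^+$, followed by one added arrow. The path specifies an element of $P_x$. The arrow specifies a copy of $P_x$ in $P(A)=I$ and a coordinate on $I_0$. So the scalar is a linear function of $h$. Conversely, these scalars span the linear functions on $\mathbb B$.

It follows that $k[\mathbb B]\to H^0(\widehat Z,\mathcal O)$ is surjective. Since $\mathbb B$ is affine, this proves the formula for $R\hat\pi_*\mathcal O$. Taking degree zero for the action that scales $h$ gives $H^0(Z,\mathcal O)=k$. So the smooth scheme $Z$ is connected, hence irreducible. ∎

### 4.3. The canonical bundle

**Lemma 4.3.** *For $l\gg0$ and $i>0$, we have $R^i\hat\pi_*\big(\omega_{\widehat Z}\otimes(\det V(A))^l\big)=0$.*

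*Proof.* By adjunction, $\omega_Z$ is the line bundle associated with the character
$$\det\operatorname{Rep}(Q^+,v)^*\otimes\det\mathbb E\otimes\det\operatorname{Lie}G .$$
The last factor is trivial. The exponent of $\det V_x$ is $m'_x-m_x$, where
$$m'_x=\sum_{a\in Q^+,\ sa=x}v_{ta}-\sum_{s\rho=x}v_{t\rho}-v_x=-\chi(S_x,P/F_0).$$

We claim that $m'_x\ge0$ if $X=X_x$ is not projective. In that case $\chi(S_x,P)=d\dim S_x(A)=0$. Choose a resolution
$$0\to\operatorname{Hom}_A(-,X'')\to\operatorname{Hom}_A(-,X')\to\operatorname{Hom}_A(-,X)\to S_x\to0$$
with $X'\in\mathcal C$ and $X''=\ker(X'\to X)$. A projective cover of $X$ is a nonsplit map in $\mathcal C$, so it factors through $X'$. Thus $X'\to X$ is surjective. Left exactness of $\operatorname{Hom}_A(-,M)$ now gives
$$m_x'=\chi(S_x,F_0)=[X,M]-[X',M]+[X'',M]\ge0 .$$

The bundle $\omega_{\widehat Z}$ differs from the pullback of $\omega_Z$ by a power of $\det V(A)=\bigotimes_x(\det V_x)^{n_x}$. We have $n_x>0$ exactly when $X_x$ is projective. So for $l\gg0$, the bundle in the statement is $\mathcal L_c$ with all $c_x\ge-m_x$. Apply Theorem 3.1(1). ∎

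### 4.4. Passage to the orbit closure

Let $\mathbb B^\circ\subset\mathbb B$ be the open set where $h|_{I_0}$ is invertible. Let $\mathbb B_1$ be the affine subspace where $h|_{I_0}=\mathrm{id}$. Then $\mathbb B^\circ=GL(I_0)\times\mathbb B_1$. Since $\hat\pi$ is $GL(I_0)$-equivariant, over $\mathbb B^\circ$ it has the form
$$\mathrm{id}\times\pi:\ GL(I_0)\times Z^\circ\to GL(I_0)\times\mathbb B_1 .\tag{6}$$
Here $Z^\circ\subset Z$ is the open set where $I=F(A)\oplus I_0$. Let $Y$ be the reduced image of $\pi$.

Over $\mathbb B^\circ$, the map $\psi$ trivializes $V(A)$. Lemmas 4.2 and 4.3 therefore give
$$R\pi_*\mathcal O_{Z^\circ}=\mathcal O_Y,\qquad R^i\pi_*\omega_{Z^\circ}=0\quad(i>0).\tag{7}$$

The assignment $h\mapsto\ker h$ identifies $\mathbb B_1$ with the scheme of complements to $I_0$ in $I$. Evaluation at $1$ identifies each complement with $k^d$. The closed subscheme of complements that are $A$-submodules is $\operatorname{rep}_A(d)$. The inverse identification is the embedding $z\mapsto(a\mapsto az)$, and both constructions work over any base ring.

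For a subfunctor $F\subset P$, the space $F(A)$ is an $A$-submodule of $I$. So $Y\subset\operatorname{rep}_A(d)$. Every $N\in O_M$ is the image of $\operatorname{Hom}_A(-,N)\in Z^\circ$. Since $Z^\circ$ is irreducible of dimension $\dim O_M$, we conclude that $Y=\overline O_M$ and that $\pi$ is generically finite.

The equality $\pi_*\mathcal O_{Z^\circ}=\mathcal O_Y$ now shows that $\pi$ is birational and that $Y$ is normal. By (7) and Grothendieck duality, the dualizing complex of $Y$ is $R\pi_*\omega_{Z^\circ}[\dim Y]$, and it is concentrated in one degree. Hence $Y$ is Cohen–Macaulay. This proves Theorem A. ∎

## 5. Proof of Theorem B

Let $\overline R$ be the quotient of $R$ by the proposed equations. At a point of $O_M$, the fibre of $L_{X,\nu}$ has dimension $[X,M]$, and $t$ acts on it nilpotently. Its zeroth Fitting ideal is therefore $(t^{[X,M]})$. Fitting ideals commute with base change, so the equations vanish on $\overline O_M$. We must prove the scheme-theoretic inclusion $\operatorname{Spec}\overline R\subset\overline O_M$.

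**Step 1: reduction to faithful $M$.** The module $A'=A/\operatorname{ann}M$ lies in $\operatorname{cogen}M$, and $[A',M]=d$. The rank conditions for its indecomposable summands hold in $\overline R$. By the formula for Fitting ideals of a direct sum, $\operatorname{Fitt}_{d-1}(L_{A'})$ vanishes in $\overline R$. This ideal is generated by the matrix entries of the elements of $\operatorname{ann}M$ acting on $\mathbf N$. So we may replace $A$ by $A'$ and use the notation of §4.

**Step 2: a larger representation.** Let $h:I\otimes\overline R\to I_0\otimes\overline R$ be the $\overline R$-point of $\mathbb B_1$ given by $\operatorname{Spec}\overline R\subset\operatorname{rep}_A(d)\subset\mathbb B_1$. Its kernel is $\mathbf N\otimes_R\overline R$.

Define a representation $W$ of $Q^\sharp$ over $\overline R$. On $Q^+$ it is $\Gamma^+e_\infty\otimes\overline R$, so that $W_\infty=\overline R$ and $W_x=P_x\otimes\overline R$. The added arrows are given by $\psi=h$. Its dimension vector $u$ satisfies $u_\infty=1$ and $u_x=v_x+[X_x,M]$.

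We claim that for every cycle element $w$ at a vertex $x$,
$$\sigma_j(w)(W)=0\qquad(j>v_x).\tag{8}$$
This is clear for $x=\infty$. Otherwise put $X=X_x$. Composition with $h$ defines
$$\eta:W_x=\operatorname{Hom}_A(X,I)\otimes\overline R\to\operatorname{Hom}_k(X,I_0)\otimes\overline R .$$
Dualize the sequence $0\to\mathbf N\otimes_R\overline R\to I\otimes\overline R\to I_0\otimes\overline R\to0$, where the last term carries the quotient $A$-module structure. Tensoring with $X$ over $A$ shows that
$$\operatorname{coker}\eta^\vee=L_X\otimes_R\overline R .$$

The paths in $w$ that avoid $\infty$ together act on $W_x$ by precomposition with some $\nu\in\operatorname{rad}\operatorname{End}_A(X)$. Any other path factors through $\eta$. Indeed, its initial segment up to the first visit to $\infty$ sends $\gamma$ to a coordinate of $h(\gamma(\xi))$, for some fixed $\xi\in X$.

Let $t$ act on $W_x^\vee$ by $W(w)^\vee$. By the preceding paragraph, the surjection $W_x^\vee\to L_{X,\nu}\otimes_R\overline R$ is $\overline R[t]$-linear. Fitting ideals increase under surjections, so
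$$\det(t-W(w))\in\operatorname{Fitt}_0(L_{X,\nu}\otimes_R\overline R)\subset t^{[X,M]}\,\overline R[t].$$
This proves (8).

**Step 3: conclusion.** By (8) and (I3), evaluation on $W$ descends to a homomorphism
$$\Theta:k[\mathbb A]^G\to\overline R,\qquad\sigma_j(w)\mapsto\sigma_j(w)(W).$$
Since $W$ satisfies the relations, $\Theta(\mathfrak r)=0$. Closed paths of $Q$ act on $W$ by nilpotent matrices with entries in $k$. So $\Theta(\varepsilon)=1$ for the element $\varepsilon$ of Theorem 3.1(3). Hence $\Theta$ kills every invariant that vanishes on $\widehat Z$. It therefore factors through
$$H^0(\widehat Z,\mathcal O)=k[\widehat Y].$$

In the proof of Lemma 4.2, the linear coordinates of $\mathbb B$ were expressed by closed paths at $\infty$. On $W$, those paths give the corresponding coordinates of $h$. Thus the closed immersion $h:\operatorname{Spec}\overline R\to\mathbb B_1$ factors through $\widehat Y\cap\mathbb B_1$. By (6), this scheme-theoretic intersection is the reduced scheme $Y=\overline O_M$. ∎

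## 6. Proofs of the corollaries

Let $A=k\Delta$ be the path algebra of a quiver $\Delta$. The part of $\operatorname{rep}_A(d)$ with dimension vector $\mathbf d$ is the associated bundle
$$GL_d\times^{GL(\mathbf d)}\operatorname{Rep}(\Delta,\mathbf d)$$
(see [B2]). Our resolution and our ideals are $GL_d$-equivariant. So Theorems A and B pass to orbit closures in $\operatorname{Rep}(\Delta,\mathbf d)$. The standard facts about quiver representations used below can be found in [R].

**Proof of Corollary C.** A Dynkin quiver has finitely many indecomposable representations, and each has endomorphism ring $k$. So Theorem A applies, and only $\nu=0$ occurs in Theorem B. The converse in characteristic zero is the theorem of Chindris [C] quoted in §1, since a normal variety is unibranch. ∎

**Proof of Corollary D.** Only finitely many indecomposables admit a nonzero map to a given preprojective module. Such a module is therefore cogen-finite. Dually, preinjective modules are gen-finite. This proves (1).

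For (2), by duality it suffices to show that $M=M_p\oplus M_r$ is cogen-finite when $M_p$ is preprojective and $M_r$ is regular. Let $X\subset M^l$ be indecomposable. Apart from finitely many $X$, we have $\operatorname{Hom}(X,M_p)=0$, and so $X\subset M_r^l$. In particular, $X$ is not preinjective.

Regular modules form an exact abelian subcategory in which every indecomposable is uniserial. Let $N$ be the smallest regular submodule of $M_r^l$ containing $X$. Every indecomposable summand of $N$ embeds in a summand of $M_r$. These summands therefore belong to a finite list that depends only on $M_r$. If $X$ is regular, then $X=N$ is on this list.

Suppose $X$ is preprojective, and let $S$ be simple regular. By minimality of $N$, the restriction map $\operatorname{Hom}(N,S)\to\operatorname{Hom}(X,S)$ is injective. Let $\boldsymbol\delta$ be the minimal positive imaginary root and $\langle\ ,\ \rangle$ the Euler form. The dimension vectors of the simple regular modules in one tube sum to $\boldsymbol\delta$, and $\operatorname{Ext}^1(X,-)$ vanishes on regular modules. Hence
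$$[N,S]\le[X,S]\le\langle\underline{\dim}X,\boldsymbol\delta\rangle\le\max_i\boldsymbol\delta_i .$$
The last inequality holds because $X$ is an Auslander–Reiten translate of an indecomposable projective, and the Coxeter transformation fixes $\boldsymbol\delta$.

This bounds the number of summands of $N$, and hence bounds $\dim X$. There are only finitely many indecomposable preprojectives of bounded dimension, so $M$ is cogen-finite. ∎
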